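\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\var}{\operatorname{Var}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Nodal sets in negative curvature]
{On the volume of nodal sets for eigenfunctions on negatively curved manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

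\begin{abstract}
On a negatively curved manifold, the nodal volume of a Laplace
eigenfunction divided by its frequency $\lambda$ is expected to converge,
and the nodal sets are expected to equidistribute. We show that both
statements are false for metrics of any prescribed finite smoothness, and
that even Yau's upper bound fails. On every closed manifold of dimension
$d\geq Ck^2$, a Baire generic $C^k$ metric has a sequence of eigenfunctions
with nodal volume at least $\lambda^{c(d/\log d)^{2/3}}$. This is the
largest order of exponent possible for any metric. The mass of these
eigenfunctions equidistributes, while their normalized nodal measures
converge to a point mass.
\end{abstract}
\maketitle

\section{Introduction}
Let $M$ be a closed connected Riemannian manifold of dimension $d$, and let
$f$ be a real eigenfunction, $\Delta f=-\lambda^2f$. Write $Z(f)$ for the
$(d-1)$-dimensional Hausdorff measure of its nodal set $f^{-1}(0)$. Yau
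conjectured that $\lambda\ll Z(f)\ll\lambda$. This is a theorem of Donnelly
and Fefferman \cite{DF} when the metric is real-analytic. For smooth
metrics, Logunov \cite{Lo1,Lo2} proved the lower bound and a polynomial
upper bound. The conjectured upper bound was recently shown to hold on
smooth surfaces \cite{OA1}, and to fail for certain smooth metrics on
$S^3$, $S^2\times\mathbb T^2$ and $S^4\times S^1$ \cite{OA2,OA3}. Put
$$\Phi(d)=(d/\log d)^{2/3}\;.$$
Xu, Yau and Zhang \cite{XYZ} proved that $Z(f)\ll\lambda^{C\Phi(d)}$ for
every Lipschitz metric, and for large $d$ found a smooth metric on
$S^{d-1}\times S^1$ with $Z(f)\geq\lambda^{c\Phi(d)}$ along a sequence.

None of the manifolds in these counterexamples admits negative curvature,
and in that setting much more than Yau's bound is expected. According to
Berry \cite{Berry}, the eigenfunctions should look like random waves.
Rudnick and Wigman \cite{RW} proved that $Z(f)/\lambda$ concentrates at a
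constant for random eigenfunctions on the torus. They offered this as
evidence for the expectation that on a negatively curved manifold
$Z(f)/\lambda$ has a limit. One also expects the nodal sets to become
uniformly distributed; Zelditch \cite{Ze} proved an analogue of this for
complex zeros.

In this paper we show that these expectations fail for $C^k$ metrics,
however large $k$ is. Our main result, Theorem~\ref{thm:main}, is that on
{\em every} closed manifold of dimension $d\geq C_0k^2$, a Baire generic
$C^k$ metric has a sequence of eigenfunctions with
$$Z(f_n)\geq\lambda_n^{c_0\Phi(d)}\;,\qquad\lambda_n\to\infty\;,$$
where $c_0,C_0>0$ are absolute constants. By the upper bound of
\cite{XYZ}, the generic metric is thus as bad as any metric can be, up to
the value of $c_0$. Moreover the sequence can be chosen so that $f_n^2$
equidistributes on $M$, while the normalized nodal measures converge to the
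Dirac mass at any prescribed point. Negative curvature is an open
condition, so all this happens for metrics arbitrarily $C^k$-close to a
hyperbolic one (Corollary~\ref{cor:negative}). It also happens arbitrarily
$C^k$-close to the flat torus of \cite{RW}.

The dimension has to grow with $k$. We prove nothing about $C^\infty$
negatively curved metrics or about low dimensions. Our sequences may be
very sparse, so the result is compatible with convergence along a
subsequence of density one.

The idea of building approximate solutions under a rough exponential
envelope, and then correcting the equation, is due to \cite{OA2,OA3} and
was developed in \cite{XYZ}. We take the envelope from \cite{XYZ} (see
Proposition~\ref{prop:XYZ}), and \S\ref{sec:fill} adapts their scheme. In
\cite{XYZ} the approximate solutions are joined to spherical harmonics
which concentrate on a great circle and are exponentially small elsewhere.
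No such eigenfunctions are available in negative curvature. What is new
here is a substitute that exists on any manifold: a wave which is spread
over all of $M$ and yet vanishes on a ball of radius $\lambda^{-O(k/d)}$.

We find this wave with the help of a small random potential. Such
potentials were used by Ingremeau and Vogel \cite{IV} to produce Gaussian
behaviour for propagated states. Our estimate combines a contour shift in
the random variables, familiar from the Anderson model \cite{CFS}, with a
moment recursion in the manner of Stein's method \cite{Ch}.

\subsection{Plan of the paper}
In \S\ref{sec:model} we show that after adding a random potential, the
pointwise Weyl law holds in a spectral window of length $\lambda^{-200k}$.
This gives a random wave which solves the eigenvalue equation very
accurately. In \S\ref{sec:hole} we remove it from a small ball. Since the
dimension is large, few rays through a given point meet the ball, and the
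wave hardly changes elsewhere. In \S\ref{sec:fill} we fill the ball with a
function having many sign changes, made of local solutions which are
constructed in the Appendix. In \S\ref{sec:exact} we turn the result into
an exact eigenfunction of a nearby conformal metric, and finish with
Baire's theorem.

\section{The model: random waves in a short window}\label{sec:model}
\subsection{Parameters}
Fix $k\geq2$, a smooth closed connected manifold $(M,g)$ of dimension
$d\geq10^6k^2$, and $x_0\in M$. Let $|x|$ be the distance from $x$ to $x_0$
and $B_r=\{|x|\leq r\}$. Fix $0<t_0<1/2$ so that $10t_0$ is less than the
convexity radius. For large $\lambda$ we set
\begin{gather*}
h=1/\lambda,\qquad A=100k,\qquad m=k+5,\\
T=h^{-2A},\qquad\rho=T^{-20/d},\qquad R=\rho^2\;.
\end{gather*}
Thus
\begin{equation}\label{eq:rho}
\rho^{d/2}=T^{-10},\qquad\rho\geq h^{1/(250k)}\;.
\end{equation}
We write $\nabla_h=h\nabla$ and $|f|_j=\sum_{i\leq j}|\nabla_h^if|$, a
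function on $M$. The $L^2$ norm is $\|\cdot\|$. Implied constants may
depend on everything fixed, but not on $h$, which is always small enough. A
{\em cutoff} between concentric balls whose radii are fixed multiples of
$r$ is a function with values in $[0,1]$, equal to $1$ on the smaller ball,
supported in the larger, with $j$-th derivatives $O(r^{-j})$.

\subsection{Propagation}
Let $\cS$ be the class of symbols on $T^*M$ supported in $\{|\xi|\leq3\}$
with $\partial^\alpha a=O(h^{-|\alpha|/20})$. We use the standard
semiclassical calculus of the operators $\Op(a)$, $a\in\cS$, including
Egorov's theorem for bounded times \cite[Chapters 4, 11, 14]{Zw}.

A function is {\em negligible} if each of its $C^j$ norms is $O(h^\infty)$.
A function $f$ with $\|f\|\leq h^{-O(1)}$ is {\em carried} by a set
$\cK\subset\{|\xi|\leq2\}$ if $f-\Op(a)f$ is negligible for some $a\in\cS$
supported within distance $O(h^{1/20})$ of $\cK$. Note that
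$h^{1/20}=o(\rho^4)$. Hence such an $f$ is negligible at distance
$\gg\rho^4$ from the projection of $\cK$.

Let $G^t$ be the geodesic flow, with speed $|\xi|$. We consider operators
$$P=P_0+q,\qquad P_0=\tfrac h2(-\Delta-\lambda^2),\qquad U(t)=e^{-itP}\;,$$
where $q$ is a smooth function with
\begin{equation}\label{eq:q}
\Im q\leq0,\qquad\nabla^jq=O(\rho^{-3-j})\quad(j\geq0)\;.
\end{equation}

\begin{lemma}\label{lem:prop}
If $f$ is carried by $\cK$ then $U(t)f$ is carried by $G^t\cK$, uniformly
for $0\leq t\leq1$, and for $|t|\leq1$ if $q$ is real.
\end{lemma}
\begin{proof}
Let $a$ be as in the definition. Choose $a_0\in\cS$, supported within
$O(h^{1/20})$ of $\cK$ and equal to $1$ within $h^{1/20}$ of $\supp a$.
Given $n$, insert $a_1,\dots,a_n\in\cS$, all equal to $1$ near $\supp a$,
with $a_j=1$ near $\supp a_{j+1}$. Put
$$A_j(t)=e^{-itP_0}\Op(a_j)e^{itP_0},\qquad f_j(t)=(1-A_j(t))U(t)f\;.$$
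Then $f_j(0)$ is negligible and $(i\partial_t-P)f_j=[q,A_j]U(t)f$. By
Egorov's theorem and the calculus, $[q,A_j]=O(h^{1/2})$ and
$[q,A_j]A_{j+1}=O(h^\infty)$ on $L^2$. Since $U(t)$ is a contraction,
$$\sup_t\|f_j\|\ll h^{1/2}\sup_t\|f_{j+1}\|+O(h^\infty)\;.$$
As $n$ is arbitrary, $\|f_0\|=O(h^\infty)$. The Sobolev norms of $f_0$ are
polynomially bounded because $U(t)$ commutes with $P$, so $f_0$ is
negligible by interpolation. Egorov's theorem for $A_0(t)$ finishes the
proof.
\end{proof}

Fix a real $\vartheta\in C_c^\infty(1/4,4)$ equal to $1$ near $1$. Take
$x\in M$, normal coordinates $y$ at $x$, and a real polynomial $p$ of
degree at most $m+1$ with coefficients in $[-1,1]$. Define
$\ell_{x,p}(f)=p(h\partial_y)f|_{y=0}$, and the {\em test vector}
$v=v_{x,p}$ by
$$\langle f,v\rangle=h^{d/2}\ell_{x,p}\big(\vartheta(-h^2\Delta)f\big)\;.$$
It is obtained by applying to $h^{d/2}\delta_x$ a pseudodifferential
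operator with bounded symbol. So $v$ is carried by
$\{\xi\in T_x^*M:1/2\leq|\xi|\leq2\}$. By Plancherel's theorem
$\|v\|\ll1$, and $\|\Op(a)v\|\ll\rho^{d/2}$ when $a\in\cS$ is supported in
a ball of radius $O(\rho)$.

\begin{lemma}\label{lem:spread}
Let $q$ be real and $\rho/10\leq|t|\leq2t_0$. If $|\psi|\leq1$ and $\psi$
is supported in a ball of radius $O(\rho|t|)$, then
$\|\psi U(t)v\|\ll T^{-10}$.
\end{lemma}
\begin{proof}
The covectors at $x$ with $|\xi|\leq2$ which $G^t$ brings within $\rho|t|$
of $\supp\psi$ lie in a ball of radius $O(\rho)$. Take $a\in\cS$ equal to
$1$ on their $\rho$-neighbourhood in $T^*M$, and supported in a ball of
radius $O(\rho)$. Then $\|\psi U(t)(1-\Op(a))v\|=O(h^\infty)$ by
Lemma~\ref{lem:prop}, and $\|\Op(a)v\|\ll\rho^{d/2}=T^{-10}$.
\end{proof}

\subsection{The random potential}
Let $\{x_b\}$ be a maximal $\rho$-separated subset of $M$. Let
$\psi_b\geq0$ be a partition of unity subordinate to the balls
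$B(x_b,2\rho)$, with $\nabla^j\psi_b=O(\rho^{-j})$. Let $\chi_b$ be a cutoff
between $B(x_b,5\rho)$ and $B(x_b,6\rho)$. We take
$$q=\sum_{|x_b|>12\rho}\omega_b\chi_b\;,$$
with independent $\omega_b\sim N(0,\sigma^2)$, $\sigma=\rho^{-2}$. Then
$q=0$ on $B_{6\rho}$. With probability $1-O(h^\infty)$ all
$|\omega_b|\leq\rho^{-3}$, and then \eqref{eq:q} holds. We call this the
good event.

\begin{proposition}\label{prop:return}
With probability $1-O(h^\infty)$, all test vectors satisfy
\begin{equation}\label{eq:return}
|\langle U(t)v,v\rangle|\leq T^{-3},\qquad\rho^4\leq|t|\leq T^2\;.
\end{equation}
\end{proposition}
\begin{proof}
We may assume $t>0$. For $t\leq2t_0$ the claim holds on the good event by
Lemma~\ref{lem:prop}. Fix $v$ and $2t_0\leq t\leq T^2$, and write
$$\cR=\langle U(t)v,v\rangle=\sum_b\cR_b,\qquad
\cR_b=\langle U(t-t_0)\psi_bU(t_0)v,v\rangle\;.$$
These quantities are always $O(1)$. On the good event $\cR_b\ll T^{-10}$ by
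Lemma~\ref{lem:spread}. By Duhamel's formula and the bounded overlap of the
$\chi_b$,
\begin{equation}\label{eq:grad}
\sum_b\Big|\frac{\partial\cR}{\partial\omega_b}\Big|\leq
\int_0^t\int_M\sum_b\chi_b\,|U(s)v|\,|U(s-t)v|\,dx\,ds\ll T^2\;.
\end{equation}

Let $\E_b$ denote expectation in $\omega_b$ alone, where $|x_b|>12\rho$. We
claim that
\begin{equation}\label{eq:mean}
\E|\E_b\cR_b|=O(h^\infty)\;.
\end{equation}
Indeed, $\cR_b$ is entire in $\omega_b$ and is $O(1)$ for
$\Im\omega_b\leq0$. Shifting the contour gives
$|\E_b\cR_b|\leq e^{1/2}\,\E_b|\cR_b(\omega_b-i\sigma)|$. So it suffices to
show that on the good event $\cR_b=O(h^\infty)$ for the absorbing potential
$q-i\sigma\chi_b$. For this potential put $f(s)=U(s)\psi_bU(t_0)v$. By
Lemma~\ref{lem:prop}, $f(s)$ is negligible outside $B(x_b,5\rho)$ for
$0\leq s\leq\rho$. For such $s$,
$$\frac d{ds}\|f\|^2=-2\sigma\langle\chi_bf,f\rangle
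=-2\sigma\|f\|^2+O(h^\infty)\;.$$
Hence $\|f(t-t_0)\|\leq\|f(\rho)\|\ll e^{-1/\rho}+O(h^\infty)$, proving
\eqref{eq:mean}.

For an integer $n\geq1$ put $Y=|\cR|^{2n-2}\overline{\cR}$, so that
$\E|\cR|^{2n}=\sum_b\E(\cR_bY)$. When $|x_b|>12\rho$ we write
$$\E(\cR_bY)=\E\big(\cR_b(Y-\E_bY)\big)+\E\big(\E_b\cR_b\cdot\E_bY\big)\;.$$
The Gaussian Poincar\'e inequality
$\E_b|Y-\E_bY|\ll\sigma\E_b|\partial Y/\partial\omega_b|$ and
\eqref{eq:mean} give
$$\E(\cR_bY)\ll_n\sigma T^{-10}\,
\E\Big(|\cR|^{2n-2}\Big|\frac{\partial\cR}{\partial\omega_b}\Big|\Big)
+O(h^\infty)\;.$$
The $O(1)$ remaining indices contribute
$O(T^{-10}\E|\cR|^{2n-2})+O(h^\infty)$. Summing with \eqref{eq:grad}, and
using $\sigma\leq T$, we find
$$\E|\cR|^{2n}\ll_nT^{-7}\,\E|\cR|^{2n-2}+O(h^\infty)\;.$$
Thus $\E|\cR|^{2n}\ll_nT^{-7n}$, and $|\cR|\leq T^{-3}/2$ with probability
$1-O(h^\infty)$. On the good event $\cR$ is Lipschitz in $t$, $x$, the
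frame at $x$ and $p$, with constant $h^{-O(1)}$. A union bound over a net
of polynomial size completes the proof.
\end{proof}

From now on $q$ is a fixed sample in the good event which satisfies
\eqref{eq:return}.

\subsection{The random wave}
Let $\phi_j$ be a real orthonormal eigenbasis of $P$, with eigenvalues
$E_j$. Fix a real even $\varphi\in C_c^\infty(-1,1)$ with
$\int\varphi^2=1$, and put
$$u_0=h^{(d-1)/2}T^{1/2}\sum_j\varphi(TE_j)\,X_j\phi_j\;,$$
with independent $X_j\sim N(0,1)$. The sum has $O(h^{-d})$ terms, and by
ellipticity each is carried by $\{|\xi|=1\}$. For any $f\in L^2$,
\begin{equation}\label{eq:crude}
\begin{split}
\E|h^{-d/2}\langle u_0,f\rangle|^2&\ll h^{-1}T\|f\|^2\;,\\
\E|h^{-d/2}\langle Pu_0,f\rangle|^2&\ll h^{-1}T^{-1}\|f\|^2\;.
\end{split}
\end{equation}

\begin{lemma}\label{lem:cov}
Uniformly in $x$ and $p$,
$$\E\,\ell_{x,p}(u_0)^2=(2\pi)^{-d}\int_{S^{d-1}}|p(i\xi)|^2d\xi+o(1)\;.$$
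\end{lemma}
\begin{proof}
Up to $O(h^\infty)$, the left side is
$h^{-1}\langle T\varphi^2(TP)v,v\rangle$. Put $\tau=\rho^4$, and take a real
even Schwartz function $\gamma$ with $\hat\gamma\in C_c^\infty$ equal to
$1$ on $[-1,1]$. We have
$$T\varphi^2(TP)-\tau\gamma(\tau P)=\frac1{2\pi}\int
\big(\widehat{\varphi^2}(t/T)-\hat\gamma(t/\tau)\big)U(t)\,dt\;.$$
The bracket is $O(1/T)$ for $|t|\leq\tau$, and the range $|t|\geq T^2$
contributes $O(h^\infty)$. By \eqref{eq:return}, we may therefore replace
$T\varphi^2(TP)$ by $\tau\gamma(\tau P)$, with an error $O(h^{-1}T^{-1})$.

For $P_0$ we use the local Weyl law with derivatives \cite{Ho,Xu}. It says
that orthonormal Laplace eigenfunctions $f_j$, with frequencies
$\lambda_j$, satisfy
$$\sum_{\lambda_j\leq\mu}\ell_{x,p}(f_j)^2=
(2\pi)^{-d}\int_{|\xi|\leq\mu}|p(ih\xi)|^2d\xi+O(\lambda^{d-1}),
\qquad\mu\leq2\lambda\;.$$
By partial summation, $h^{-1}\langle\tau\gamma(\tau P_0)v,v\rangle$ has the
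asserted asymptotics, and $y_0=(\tau P_0+i)^{-1}v$ satisfies
$\|y_0\|^2\ll h/\tau$.

It remains to compare $P$ with $P_0$. Put $y=(\tau P+i)^{-1}v$ and
$\gamma_1(s)=(1+s^2)\gamma(s)$, so that
$\langle\gamma(\tau P)v,v\rangle=\langle\gamma_1(\tau P)y,y\rangle$. Since
$\tau q=O(\rho)$, the resolvent identity gives
$\|y-y_0\|\ll\rho\|y_0\|$. Fourier inversion and Duhamel's formula give
$\|\gamma_1(\tau P)-\gamma_1(\tau P_0)\|\ll\rho$. So replacing $P$ by $P_0$
costs $O(h^{-1}\tau\rho\|y_0\|^2)=O(\rho)$.
\end{proof}

We shall use the following consequence of Sobolev's inequality in $L^{4d}$
on balls of radius $h$, together with Markov's inequality. If $X$ is a
smooth centred Gaussian field and $\E|X|_{m+1}^2\ll s^2$ on the
$h$-neighbourhood of a set, then on that set
\begin{equation}\label{eq:sup}
\sup|X|_m\leq h^{-1/2}s\qquad\text{with probability }1-o(1)\;.
\end{equation}

\begin{proposition}\label{prop:u0}
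With probability $1-o(1)$ we have, at every point of $M$,
\begin{equation}\label{eq:u0}
|u_0|_m\leq h^{-1},\qquad|Pu_0|_m\leq h^{A-1},\qquad
|\nabla_h^2u_0|\geq h\;.
\end{equation}
There is $c_d>0$ such that $\int\psi u_0^2\to c_d\int\psi$ in probability,
for each $\psi\in C(M)$.
\end{proposition}
\begin{proof}
The first two bounds follow from \eqref{eq:sup}, using Lemma~\ref{lem:cov}
and \eqref{eq:crude} respectively. By Lemma~\ref{lem:cov}, the traceless
part of $\nabla_h^2u_0(x)$ is a uniformly non-degenerate Gaussian vector of
dimension $n=d(d+1)/2-1$. So $|\nabla_h^2u_0(x)|\leq2h$ has probability
$O(h^n)$. As $n>4d$, with probability $1-o(1)$ this happens at no point of
an $h^4$-net, and the first bound then gives the third.

The mean of $\int\psi u_0^2$ is given by Lemma~\ref{lem:cov} with $p=1$.
The covariance operator of $u_0$ has trace $O(1)$ and norm $O(h^{d-1}T)$.
Hence the variance of $\int\psi u_0^2$ is $O(h^{d-1}T)=o(1)$.
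\end{proof}

\section{A hole in the random wave}\label{sec:hole}
In this section we show:
\begin{proposition}\label{prop:hole}
With probability $1-o(1)$ there is a smooth real function $u_1$ such that
\begin{enumerate}
\item $u_1=0$ on $B_{2R}$, and $Pu_1$ is negligible on $B_{3\rho}$;
\item $|u_1-u_0|_m\leq h^{A-1}$ outside $B_\rho$;
\item $\|u_1-u_0\|=o(1)$, and $|u_1|_m\ll h^{-d}$ everywhere.
\end{enumerate}
\end{proposition}
\begin{proof}
We cut $u_0$ off, and carry the resulting error away along rays which miss
the hole. Let $\zeta$ be a cutoff between $B_{4R}$ and $B_{5R}$, and
$\zeta_1$ a cutoff between $B_{3\rho}$ and $B_{4\rho}$. The error to be
removed is
\begin{equation}\label{eq:eta}
\eta=\zeta_1P\big((1-\zeta)u_0\big)=-[P,\zeta]u_0+\zeta_1(1-\zeta)Pu_0\;.
\end{equation}
It is carried by $\{4R\leq|x|\leq4\rho,\ |\xi|=1\}$. Choose $a_\pm\in\cS$
with $a_++a_-=1$ within distance $R/2$ of this set, and with $a_\pm$
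supported where
$$3R\leq|x|\leq5\rho,\qquad\tfrac12\leq|\xi|\leq2,\qquad
\pm\langle\xi,\nabla|x|\rangle\geq-|\xi|/10\;.$$
For $0\leq\pm t\leq2t_0$, geodesics starting in $\supp a_\pm$ stay outside
$B_{2.9R}$, by comparison with the Euclidean case and the convexity of
small balls. Fix $\chi\in C_c^\infty(-2t_0,2t_0)$ equal to $1$ on
$[-t_0,t_0]$, and put
$$\Theta=\sum_\pm\pm i\int_{\pm t>0}\chi(t)U(t)\Op(a_\pm)\eta\,dt\;.$$
Since $PU(t)=i\partial_tU(t)$, integration by parts gives
$$P\Theta=\Op(a_++a_-)\eta+
\sum_\pm\pm\int_{\pm t>0}\chi'(t)U(t)\Op(a_\pm)\eta\,dt\;.$$
By Lemma~\ref{lem:prop}, $\Theta$ is carried by $\{|\xi|=1\}$ and is
negligible on $B_{2.8R}$, and $P\Theta-\eta$ is negligible on $B_{3\rho}$.
With a cutoff $\zeta_0$ between $B_{2R}$ and $B_{2.5R}$, the function
$$u_1=(1-\zeta)u_0-(1-\zeta_0)\Re\Theta$$
therefore satisfies (1). By \eqref{eq:u0} we have $\|\zeta u_0\|=o(1)$ and
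$\|\Theta\|\ll\|\eta\|\ll h^{-1}R^{d/2-1}+h^{A-1}$. Sobolev's inequality
then gives $|\Theta|_m\ll h^{-d/2}$, and (3) follows.

For (2), let $|x|\geq\rho/2$ and $v=v_{x,p}$. Up to a negligible error,
$\ell_{x,p}(\Theta)$ is an integral over $|t|\leq2t_0$, with bounded
weight, of the Gaussian variables
$$h^{-d/2}\langle\eta,\Op(a_\pm)^*U(-t)v\rangle\;.$$
By \eqref{eq:crude}, the second term of \eqref{eq:eta} contributes variance
$O(h^{-1}T^{-1})$. For the first term, let $\psi$ be a cutoff between
$B_{6R}$ and $B_{7R}$. Then
$$\|[P,\zeta]^*\Op(a_\pm)^*U(-t)v\|\ll R^{-1}\|\psi U(-t)v\|+O(h^\infty)
\ll R^{-1}T^{-10}\;,$$
by Lemma~\ref{lem:prop} if $|t|\leq\rho/10$, and otherwise by
Lemma~\ref{lem:spread}, as $R=\rho^2$. So by \eqref{eq:crude} this term
also contributes $O(h^{-1}T^{-1})$. Thus $\E|\Theta|_{m+1}^2\ll h^{2A-1}$
outside $B_{\rho/2}$, and \eqref{eq:sup} gives (2).
\end{proof}

We now fix samples $u_0,u_1$ satisfying \eqref{eq:u0} and
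Proposition~\ref{prop:hole}. We can do so with
$\int\psi u_0^2=c_d\int\psi+o(1)$ for all $\psi$ in any given finite subset
of $C(M)$.

\section{Filling the hole}\label{sec:fill}
\subsection{The height function}
A solution whose modulus varies like $e^{NF}$ can oscillate at frequency
$N|\nabla F|$. We need a height $F$ with a very large gradient, under which
localized solutions exist. It is supplied by the following result, which is
\cite[Proposition 2.4]{XYZ} for the round metric; the conditions are
(2.9)--(2.15) there, where our $d$ and $N$ are called $n$ and $k$. On the
unit sphere $S^d\subset\R^{d+1}$ put $\mathsf t(z)=1-z_1^2-z_2^2$.

\begin{proposition}[Xu--Yau--Zhang]\label{prop:XYZ}
For large $d$ there are $0<\delta<1$, with $\delta\,\Phi(d)$ between
positive absolute constants, a number $0<\alpha<1/4$, and coordinate balls
$\Omega\Subset\Omega'\Subset\{\mathsf t>7/8\}$, with the following
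property. For arbitrarily large $N$ there is $F:S^d\to\R$, with Lipschitz
constant $N^{O(1)}$ and equal to $-\alpha\mathsf t$ on
$\{\mathsf t\leq3/4\}$, such that each $z$ with $\mathsf t(z)\geq2/3$ has a
radius $r_z\ll1$ and a $C^3$ function $F_z\leq F$ on $B(z,2r_z)$ with
$F_z(z)=F(z)$. Writing
$$Q_z=(1+|dF_z(z)|^2)^{1/2},\qquad
H_z(y)=\frac{F_z(\exp_z(r_zy))-F(z)}{r_zQ_z}\quad(|y|<2)\;,$$
we have, with constants independent of $N$ and $z$:
\begin{enumerate}
\item $r_z\gg N^{-1/(2\delta)}$, $Q_z\asymp r_z^{\delta-1}$ and
$\|H_z\|_{C^3}\ll1$;
\item there are a unit vector $e$ and $L\asymp1$ with $dH_z(0)e=0$ and
$\nabla^2H_z(0)\geq L(2ee^T-I)+cI$, where $c>0$;
\item $z\mapsto r_z$ has Lipschitz constant $O(1)$ on $\Omega'$, and
$\int_\Omega r_z^{\delta-1}dz\gg N^{1/(4\delta)}$.
\end{enumerate}
\end{proposition}

\begin{lemma}\label{lem:osc}
We have $-C\log N\leq F\leq0$.
\end{lemma}
\begin{proof}
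Let $E=\{\mathsf t\geq2/3\}$ and take $x$ with $\mathsf t(x)>3/4$. Let
$\theta$ be the distance from $x$, and $\Gamma=\log\tan(\theta/2)$. The
Hessian of $\Gamma$ has the eigenvalues $\pm\cos\theta/\sin^2\theta$. By
(2), the largest and smallest eigenvalues of the Hessian of $F_z$ at $z$
have a positive sum. Hence for $b\geq0$, the function $F-b\Gamma$ has no
local maximum in the interior of $E$ at a point where $b\Gamma$ is smooth.
Taking $b=0$ gives $F\leq0$.

Let $y$ be a point of $\{\mathsf t=0.7\}$ nearest to $x$. Then
$c\leq\theta(y)\leq\pi/2$ and $\theta\geq\theta(y)+c$ on $\partial E$, for
an absolute $c>0$. For $b=1/c$, the function $F-b\Gamma$ is therefore larger
at $y$ than anywhere on $\partial E$. So for small $s$, its maximum over
$E\setminus B(x,s)$ is attained on $\partial B(x,s)$, and
$\max_{\partial B(x,s)}F\geq-1+b\log(s/2)$. Take $s=N^{-C}$ and use the
Lipschitz bound.
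\end{proof}

From now on $\lambda=N^{10}$, with $N$ as in Proposition~\ref{prop:XYZ}.
Fix a small $a>0$. By (1), (3) and the pigeonhole principle, there are
$z_0\in\Omega$ and $r_*$ such that
$\Omega_*=\{z\in B(z_0,a/4):r_*\leq r_z<2r_*\}$ satisfies
\begin{equation}\label{eq:pigeon}
r_*^{\delta-1}\vol_{S^d}(\Omega_*)\gg N^{1/(4\delta)}/\log N\;.
\end{equation}
We identify $B(z_0,3a)\subset\Omega'$ with $B_{3R}\subset M$, by normal
coordinates at the two centres and dilation by $R/a$. In this way $F$,
$r_z$ and $\Omega_*$ are transferred to $M$. For $z\in B_R$ put
$$l_z=Rr_z/a,\qquad K_z=Nr_zQ_z,\qquad\text{so that}\quad
N^{1/2}\ll K_z\ll N\;.$$

On $B(z_0,3a)$, the round metric and $(a/R)^2g$ have bounded derivatives
and differ by $O(a)$ in $C^1$. The change between their normal coordinates
at $z$ is thus bounded in $C^3$, and its $2$-jet is within $O(a)$ of the
identity. So for small $a$, condition (2) survives the change, with $c/2$
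for $c$ and with $e$ moved by $O(a)$. Rotate $e$ to the last coordinate
vector and write $y=(y',y_d)$. Taylor's formula gives, now with the
exponential map of $g$,
\begin{equation}\label{eq:support}
NF(\exp_z(l_zy))\geq NF(z)+K_z\Big(p_z\cdot y'+
\frac L2(y_d^2-|y'|^2)+c'|y|^2\Big)
\end{equation}
for $|y|\leq K_z^{-1/4}$. Here $c'>0$ and
$|p_z|=(1+O(a))|dH_z(0)|$. We put
$$\kappa_z=\big(K_z^2|p_z|^2+\lambda^2l_z^2\big)^{1/2}\;.$$
Since $Q_z\leq1+Q_z|dH_z(0)|$ and $Nr_z\leq\lambda l_z$, we have
$K_z\leq3\kappa_z$. The local frequency at $z$ will be
\begin{equation}\label{eq:mu}
\mu_z=\kappa_z/l_z\asymp\lambda+Nr_z^{\delta-1}/R\;.
\end{equation}

\subsection{Local solutions}
Define the weight
$$W=\max\big(e^{NF},\,W_0\big)\ \text{ on }B_R,\qquad
W_0=e^{-N^2(1-|x|/R)_+}\;,$$
and $W=W_0=1$ outside $B_R$. By Lemma~\ref{lem:osc}, $W=e^{NF}>W_0$ on
$B_{3R/4}$, $W\geq e^{NF}$ on $B_{3R}$, and $\log W$ has Lipschitz constant
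$h^{-O(1)}$. A point $z\in B_{3\rho}$ is {\em inner} if $W(z)>W_0(z)$, and
{\em outer} otherwise.

In what follows $J$ is a large fixed accuracy parameter. The letter $D$
denotes exponents which may change from line to line, but {\em do not depend
on $J$}. The next lemma is proved in Appendix~\ref{sec:local}.

\begin{lemma}\label{lem:local}
For each $z\in B_{3\rho}$ there are smooth complex functions
$w_{z,0},\dots,w_{z,d-1}$, supported in $B_{4\rho}$, such that
\begin{enumerate}
\item $|w_{z,j}|_m\leq h^{-D}W$ on $M$, and $|Pw_{z,j}|_m\leq h^JW$ on
$B_{3\rho}$;
\item for all unit vectors $(b_0,b)\in\R\times T_zM$,
$$\sum_j|b_0w_{z,j}(z)+dw_{z,j}(z)b|^2\geq h^DW(z)^2\;;$$
\item if $z$ is outer then $w_{z,j}=0$ on $B_{R/2}$;
\item if $z$ is inner then, in the coordinates $y$ of \eqref{eq:support},
$w_{z,j}=\chi(K_z^{1/3}y)\tilde w$. Here $\chi$ is a fixed cutoff between
the balls of radii $1/2$ and $1$, and for $|y|\leq2K_z^{-1/3}$ the function
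$\tilde w$ is nonzero and satisfies
$$|\tilde w|\ll e^{-c'K_z|y|^2}W,\qquad
\nabla_y\log\tilde w=(K_zp_z,\,i\kappa_z)+o(\kappa_z)\;.$$
\end{enumerate}
\end{lemma}

\subsection{Sign changes}
Use normal coordinates at $x_0$, with basis $e_1,\dots,e_d$. Put
$$s=\epsilon_0/\mu_*,\qquad\mu_*=\lambda+Nr_*^{\delta-1}/R\;,$$
with $\epsilon_0>0$ small and fixed. For continuous $f$ define
$$\mathcal Z(f)=\frac1s\sum_{j=1}^d
\vol\{x\in\Omega_*:f(x)f(x+se_j)<0\}\;.$$
If $x$ belongs to the $j$-th set, there is a zero on the segment
$[x,x+se_j]$. Integrating over lines parallel to $e_j$ gives
\begin{equation}\label{eq:crofton}
\mathcal H^{d-1}(f^{-1}(0)\cap B_R)\gg\mathcal Z(f)\;.
\end{equation}
By Fatou's lemma, $\mathcal Z$ is lower semicontinuous under $L^2$
convergence.

\begin{proposition}\label{prop:u2}
For every $J$ and all large $N$ as above, there is a smooth real function
$u_2$ with $|u_2-u_1|_m\leq h^A$ on $M$, such that on $B_{3\rho}$
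\begin{equation}\label{eq:inner}
|u_2|_m\leq h^{-D}W,\qquad|Pu_2|_m\leq h^{J-D}W,\qquad|u_2|_1\geq h^DW\;,
\end{equation}
and
\begin{equation}\label{eq:many}
\mathcal Z(u_2)\gg\lambda^{1/(40\delta)-80A}\;.
\end{equation}
\end{proposition}
\begin{proof}
Take a net in $B_{3\rho}$ whose spacing is a large power of $h$. By
Lemma~\ref{lem:local}(1), the power can be chosen independently of $J$ so
that (2) of that lemma holds, up to a constant, at every $x\in B_{3\rho}$
for the functions attached to the nearest net point. Let $w_\nu$ run over
all functions attached to net points, and put
$$u_2=u_1+h^{D_1}\Re\sum_\nu c_\nu w_\nu\;,$$
where the real and imaginary parts of the $c_\nu$ are independent
$N(0,1)$ variables. With probability $1-o(1)$ all $|c_\nu|\leq h^{-1}$. We
choose $D_1$, independently of $J$, so that then $|u_2-u_1|_m\leq h^AW$. As
$u_1$ vanishes wherever $W<1$, the first two bounds in \eqref{eq:inner}
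follow from Proposition~\ref{prop:hole} and Lemma~\ref{lem:local}.

At each $x\in B_{3\rho}$, the Gaussian vector $(u_2,\nabla_hu_2)/W$ has
density at most $h^{-D}$ in $\R^{d+1}$. So $|u_2|_1\leq2\epsilon W$ at $x$
with probability at most $h^{-D}\epsilon^{d+1}$. By the upper bound on
second derivatives, to obtain $|u_2|_1\geq\epsilon W$ everywhere it
suffices to avoid this event on a net of $h^{-D}\epsilon^{-d}$ points. The
total probability of failure is $o(1)$ when $\epsilon$ is a large power of
$h$. This proves \eqref{eq:inner} with probability $1-o(1)$.

Now fix $x\in\Omega_*$. Only inner points $z$ contribute to $u_2$ at $x$
and at the points $x+se_j$. Those which do lie within $l_zK_z^{-1/3}+s$ of
$x$, so $r_z\asymp r_*$ by Proposition~\ref{prop:XYZ}(3), and
$\mu_z\asymp\mu_*$ by \eqref{eq:mu}. In the coordinates $y$ the step has
length $O(1/\kappa_z)=o(K_z^{-1/3})$. By Lemma~\ref{lem:local}(4), the
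values of $\tilde w$ at these $d+1$ points are comparable, and they are
$O(h^\infty)W(x)$ unless the cutoff equals $1$ at all of them. Hence
$$w_\nu(x+se_j)=\gamma_{\nu,j}w_\nu(x)+O(h^\infty)W(x)\;,$$
where $|\gamma_{\nu,j}|\asymp1$ and
$\arg\gamma_{\nu,j}=s\mu_z\langle n_\nu,e_j\rangle+o(1)$ for a unit vector
$n_\nu$. As $s\mu_z\asymp\epsilon_0$ is small, we have
$\sum_j(\Im\gamma_{\nu,j})^2\gg1$. Also
$\sum_\nu|w_\nu(x)|^2\geq h^DW(x)^2$. So there is $j$ such that for all real
$b$,
\begin{align*}
\var\big(u_2(x+se_j)-bu_2(x)\big)
&\gg h^{2D_1}\sum_\nu|w_\nu(x)|^2\\
&\gg\var\big(u_2(x+se_j)\big)\;.
\end{align*}
The centred Gaussians $u_2(x)$ and $u_2(x+se_j)$ thus have correlation
bounded away from $1$, and have opposite signs with probability $\gg1$.

It follows that $\E\mathcal Z(u_2)\gg\vol(\Omega_*)/s$. As always
$\mathcal Z\leq d\vol(\Omega_*)/s$, we have
$\mathcal Z(u_2)\gg\vol(\Omega_*)/s$ with probability $\gg1$. Finally, by
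\eqref{eq:pigeon},
$$\frac{\vol(\Omega_*)}s\gg
R^d\vol_{S^d}(\Omega_*)\frac{Nr_*^{\delta-1}}R
\gg R^dN^{1/(4\delta)}=\lambda^{1/(40\delta)-80A}\;.\qedhere$$
\end{proof}

\section{An exact eigenfunction}\label{sec:exact}
In this section we prove:
\begin{theorem}\label{thm:main}
There are absolute constants $c_0,C_0>0$ with the following property. Let
$k\geq2$ and let $M$ be a closed connected manifold of dimension
$d\geq C_0k^2$. For every metric in a residual set of $C^k$ metrics on $M$,
and every $x_0\in M$, there are real eigenfunctions $f_n$ with $\|f_n\|=1$
and frequencies $\lambda_n\to\infty$ such that
\begin{enumerate}
\item $Z(f_n)\geq\lambda_n^{c_0\Phi(d)}$;
\item the measures $Z(f_n)^{-1}\mathcal H^{d-1}|_{f_n^{-1}(0)}$ converge
weakly to the Dirac mass at $x_0$;
\item the measures $f_n^2\,d\vol$ converge weakly to $d\vol/\vol(M)$.
\end{enumerate}
The same holds for a residual subset of the conformal class
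$\{e^\phi g:\phi\in C^k(M)\}$ of any smooth metric $g$.
\end{theorem}

Negative sectional curvature is open in $C^2$, and closed hyperbolic
manifolds exist in every dimension \cite{Bo}. So we obtain:
\begin{corollary}\label{cor:negative}
For every $k\geq2$ and every $p$ there is a closed manifold with a
negatively curved $C^k$ metric on which $Z(f)/\lambda^p$ is unbounded and
the nodal sets do not equidistribute. The metric can be taken conformal and
arbitrarily $C^k$-close to a hyperbolic metric.
\end{corollary}

\subsection{Plan of the proof}
Put
$$\cL=2hP=-h^2\Delta+V_0-1,\qquad V_0=2hq\;.$$
By \eqref{eq:rho} and \eqref{eq:q}, $\|V_0\|_{C^k}\ll h^{1/2}$. We would like
to absorb the error $\cL u_2$ into the potential. This is possible where
the error is very small compared with $|u_2|_1$, as it is on $B_{3\rho}$.
Elsewhere the error is $O(h^{A-1})$, but a random wave has points at which
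$|u_0|_1$ is about $h^d$, which is far smaller. So we first remove the
error from a ``singular set'' containing these points. We then absorb what
remains, and finally trade the potential for a conformal factor.

\subsection{The singular set}
Put $b=u_0^2+|\nabla_hu_0|^2$. The singular set is $\{b\leq h^8\}$. By
\eqref{eq:u0}, on this set
\begin{equation}\label{eq:sub}
h^2\Delta b\geq2|\nabla_h^2u_0|^2-O(h^3)\geq h^2,\qquad
|\nabla_hb|\ll h^3\;.
\end{equation}
Take smooth $\theta_1,\theta_2:[0,\infty)\to[0,1]$, with $\theta_1=0$ on
$[0,\frac14]$ and $\theta_1=1$ on $[\frac12,\infty)$, and with
$\theta_2(t)=t$ on $[0,\frac12]$ and $\theta_2$ constant on $[1,\infty)$.
Define
$$\Lambda=h^{-11}\theta_1(b/h^8),\qquad S=2-\theta_2(b/h^8)\;.$$

\begin{lemma}\label{lem:max}
The operator $\cL+\Lambda$ is invertible. If $\phi$ is real and smooth with
$|\nabla_h\phi|,|h^2\Delta\phi|\leq1$, and $f$ is real and smooth with
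$|f|\leq e^\phi$, then $|(\cL+\Lambda)^{-1}f|\leq2e^\phi$.
\end{lemma}
\begin{proof}
We have $1\leq S\leq2$, $|\nabla_hS|\ll h^{-5}$ and
$|h^2\Delta S|\ll h^{-10}$, and so
$$e^{-\phi}(\cL+\Lambda)(Se^\phi)=-h^2\Delta S+\Lambda S+O(h^{-5})\;.$$
Where $b\leq h^8/2$, \eqref{eq:sub} gives $-h^2\Delta S\geq h^{-6}$.
Elsewhere $\Lambda S\geq h^{-11}$. Thus
$(\cL+\Lambda)(Se^\phi)\geq e^\phi$ everywhere. If $y$ is real and
$|(\cL+\Lambda)y|\leq e^\phi$, then looking at a maximum of
$\pm y/(Se^\phi)$ shows that $|y|\leq Se^\phi$. In particular the
self-adjoint elliptic operator $\cL+\Lambda$ has no kernel.
\end{proof}

Let $\zeta$ be a cutoff between $B_\rho$ and $B_{2\rho}$, and put
$$f=(1-\zeta)\cL u_2,\qquad y=(\cL+\Lambda)^{-1}f,\qquad
u_3=u_2-(1-\zeta)y\;.$$
By \eqref{eq:u0} and Propositions~\ref{prop:hole} and \ref{prop:u2}, we have
$|f|_{m-2}\ll h^{A-1}$ on $M$ and $|f|_{m-2}\ll h^{J-D}$ on $B_{3\rho}$.
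Lemma~\ref{lem:max} with $\phi=0$ gives $y\ll h^{A-1}$. Next take
$\phi=-h^{-1/2}\zeta'$, with $\zeta'$ a cutoff between $B_{2.5\rho}$ and
$B_{2.8\rho}$. Then $f$ is the sum of a term $O(h^{J-D})$ and a term
$O(e^\phi)$, so the lemma gives $y\ll h^{J-D}$ on $B_{2.5\rho}$.

Since $\nabla^j\Lambda\ll h^{-11-11j}$ for $j\leq m-1$, interior elliptic
estimates on balls of radius $h^{11}$ yield
$$|\nabla^jy|\ll h^{A-1-11j}\ \text{ on }M,\qquad
|\nabla^jy|\ll h^{J-D}\ \text{ on }B_{2\rho}\qquad(j\leq k+4)\;.$$
Recall that $W=1$ on the support of $1-\zeta$. For large $J$ we therefore
have, on $B_{2\rho}$,
\begin{equation}\label{eq:in3}
|u_3|_{k+4}\leq h^{-D}W,\qquad|\cL u_3|_{k+2}\leq h^{J-D}W,\qquad
|u_3|_1\geq h^DW\;.
\end{equation}
Outside $B_{2\rho}$ we have $\cL u_3=\Lambda y$, and for $j\leq k+3$
\begin{equation}\label{eq:out3}
|\nabla^j(u_3-u_0)|\ll h^{A-1-11j},\qquad
|\nabla^j\cL u_3|\ll h^{A-12-11j}\;.
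\end{equation}
The first of these bounds holds outside $B_\rho$ as well. Since $\Lambda=0$
where $b\leq h^8/4$, we also have $|u_3|_1\gg h^4$ on
$\supp(\cL u_3)\setminus B_{2\rho}$.

\subsection{The nonsingular set}
\begin{lemma}\label{lem:potential}
If $J$ is large enough, there are smooth real functions $V$ and $u$ with
$\|V\|_{C^k}=o(1)$, such that $u$ spans the kernel of $-h^2\Delta+V-1$.
Moreover $u$ is the product of $u_3$ and a smooth function which is
uniformly $1+o(1)$.
\end{lemma}
\begin{proof}
Put $e=\cL u_3$ and
$$\beta=\frac e{2(u_3^2+|\nabla_hu_3|^2)}\;,\qquad u=u_3(1+\beta u_3)\;.$$
The denominator does not vanish on $\supp e$, so $\beta$ is smooth. Using
$e-2\beta|\nabla_hu_3|^2=2\beta u_3^2$, we compute $\cL u=u_3\Xi$, where
$$\Xi=2\beta e-4\nabla_h\beta\cdot\nabla_hu_3-u_3h^2\Delta\beta
+(3-V_0)\beta u_3\;.$$
On $B_{2\rho}$, \eqref{eq:in3} gives $|\beta|_{k+2}\leq h^{J-D}/W$. So
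$\beta u_3$ and $\Xi$ are $O(h^{J-D})$ in $C^k$ there. We now fix $J>D+1$.

Outside $B_{2\rho}$, the denominator of $\beta$ is $\gg h^8$ on $\supp e$,
and its $j$-th derivatives are $O(h^{-22-11j})$. By \eqref{eq:out3},
$\nabla^j\beta\ll h^{A-20-41j}$ for $j\leq k+2$. So $\beta u_3$ and $\Xi$
have $C^k$ norm $O(h^{A-103-41k})=O(h)$ there. Thus
$V=V_0-\Xi/(1+\beta u_3)$ is $o(1)$ in $C^k$, and
$(-h^2\Delta+V-1)u=0$.

To make the kernel one-dimensional, take a nonzero smooth $\gamma\geq0$
supported in a small ball on which $u\neq0$. The function $e^{t\gamma}u$
solves the equation with the smooth potential
$$V_t=V+th^2u^{-2}\dv(u^2\nabla\gamma)+t^2h^2|\nabla\gamma|^2\;.$$
If $\psi$ is in the kernel at $t=0$, then $\dv(u^2\nabla(\psi/u))=0$ on the
ball. Integrating by parts twice,
$$\int\psi^2\,\partial_tV_t|_{t=0}=2h^2\int\gamma u^2|\nabla(\psi/u)|^2\;.$$
By unique continuation this is positive unless $\psi$ is a multiple of $u$.
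First-order perturbation theory shows that for small $t\neq0$ the kernel is
spanned by $e^{t\gamma}u$. We replace $V,u$ by $V_t,e^{t\gamma}u$ with $t$
sufficiently small.
\end{proof}

\subsection{A conformal change of metric}
\begin{lemma}\label{lem:conformal}
There is a smooth $w$ with $\|w-1\|_{C^k}=o(1)$, such that $\lambda^2$ is a
simple eigenvalue of the metric $g'=w^{4/(d-2)}g$, with eigenfunction
$u/w$.
\end{lemma}
\begin{proof}
Put $\nu=(d+2)/(d-2)$. We solve
\begin{equation}\label{eq:w}
-h^2\Delta w+w^\nu-w+Vw=0\;.
\end{equation}
With $w=1+y$ this reads
$$(\nu-1-h^2\Delta)y=-V(1+y)-\big((1+y)^\nu-1-\nu y\big)\;.$$
The heat semigroup has norm at most $Ce^{Ct}$ on $C^k(M)$. Therefore
$$(\nu-1-h^2\Delta)^{-1}=\int_0^\infty e^{-(\nu-1)t}e^{th^2\Delta}dt$$
is bounded on $C^k(M)$ uniformly for small $h$. The contraction principle
gives a solution with $\|y\|_{C^k}\ll\|V\|_{C^k}$, which is smooth by
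elliptic regularity. For any $\psi$ we have
$\Delta_{g'}(\psi/w)=w^{-\nu-1}(w\Delta\psi-\psi\Delta w)$. By
\eqref{eq:w},
$$(-h^2\Delta_{g'}-1)(\psi/w)=w^{-\nu}(-h^2\Delta+V-1)\psi\;,$$
and Lemma~\ref{lem:potential} finishes the proof.
\end{proof}

\subsection{Concluding the proof of Theorem~\ref{thm:main}}
We have $1/\delta\gg\Phi(d)$ with an absolute constant, $A=100k$, and
$\Phi(d)/\sqrt d\to\infty$. So we may choose $c_0$ and $C_0\geq10^6$ such
that for $d\geq C_0k^2$ Proposition~\ref{prop:XYZ} applies and
$$\frac1{40\delta}-80A>c_0\Phi(d)>5\;.$$

Fix a reference distance on $M$, a dense sequence $x_i\in M$, and a dense
sequence $\psi_j\in C(M)$. Let $\mathcal U_{i,n}$ be the set of $C^k$
metrics which have a normalized eigenfunction $f$, of frequency
$\lambda>n$, such that
\begin{enumerate}
\item[(a)] its nodal volume in $B(x_i,1/n)$ exceeds $\lambda^{c_0\Phi(d)}$;
\item[(b)] its nodal volume outside $B(x_i,1/n)$ is less than $\lambda^4$;
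\item[(c)] $\big|\int\psi_jf^2-\vol(M)^{-1}\int\psi_j\big|<1/n$ for
$j\leq n$.
\end{enumerate}
We claim that the interior of $\mathcal U_{i,n}$ is dense.

Smooth metrics are dense, so take a smooth $g$ and perform the construction
with $x_0=x_i$ and the test functions $1,\psi_1,\dots,\psi_n$. The metric
$g'$ of Lemma~\ref{lem:conformal} tends to $g$ in $C^k$ as $N\to\infty$. We
show that it is interior to $\mathcal U_{i,n}$ once $N$ is large. The
eigenvalue $\lambda^2$ of $g'$ is simple. So by perturbation theory and the
Schauder estimates, every metric sufficiently $C^k$-close to $g'$ has an
eigenvalue as close as we please to $\lambda^2$, with an eigenfunction $f$
as close as we please to $u/w$ in $C^2$. Recall that $u/w$ is $u_3$ times a
positive smooth function.

On $B_R$ the functions $u/w$ and $u_2$ have the same sign. So (a) follows
from \eqref{eq:crofton}, \eqref{eq:many} and the lower semicontinuity of
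$\mathcal Z$. Since $\|u/w-u_0\|=o(1)$, (c) follows after normalizing $f$
from our choice of $u_0$.

For (b), cover $M\setminus B_{2\rho}$ by $O(h^{-3d})$ balls of radius
$\epsilon h^3$, with $\epsilon$ small and fixed, and use normal coordinates
on each. By \eqref{eq:u0} and \eqref{eq:out3}, the Hessian of $u_3$ has
norm at least $h^{-1}/2$ at the centre, and varies by $O(\epsilon h^{-1})$
on the ball. Let $e_1,\dots,e_d$ be an orthonormal eigenbasis at the centre,
with $e_1$ belonging to an eigenvalue of largest modulus. The second
derivatives of $u_3$ in the $d$ directions $e_1$ and $e_1+e_j/2$, $j\geq2$,
do not vanish on the ball. The nodal set of $f$ is that of a function
arbitrarily $C^2$-close to $u_3$. Within the ball, it therefore lies in
countably many $C^1$ hypersurfaces, and meets each line in these directions
at most twice. By the area formula its volume there is $O(h^{3(d-1)})$. The
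total is $O(\lambda^3)$, which gives (b) and proves the claim.

Hence $\bigcap_{i,n}\mathcal U_{i,n}$ is residual. Given a metric in this
set and a point $x_0$, choose $x_{i_n}\to x_0$ and let $f_n$ be the
eigenfunction provided by $\mathcal U_{i_n,n}$. Then (a)--(c) give
(1)--(3). Since $g'$ is conformal to $g$, the same argument works within a
conformal class. \qed

\appendix
\section{The construction of local solutions}\label{sec:local}
Here we prove Lemma~\ref{lem:local}, using geometric optics and Gaussian
beams (cf.\ \cite{Ra} and \cite[\S2.2]{XYZ}). On $B_{4\rho}$ we have $q=0$,
so $P=-\frac h2(\Delta+\lambda^2)$. We drop the subscript $z$, and put
$y_0=0$. The truncation order $n_0$ is large in terms of $J$. It affects
the implied constants, but not the exponents $D$.

\medskip
\noindent{\bf Step 1: Outer points.}
Here $|z|\geq3R/4$. Take a geodesic through $z$ tangent to the sphere
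$\{|x|=|z|\}$. By convexity, $|x|\geq|z|$ along it, up to a fixed distance
from $z$. Let $(y',y_d)$ be Fermi coordinates for the hypersurface obtained
by exponentiating its normal space at $z$, so that $y_d$ is the signed
distance from the hypersurface. Solve the transport equations
$$(2\partial_{y_d}+\Delta y_d)a_n=i\Delta a_{n-1},\qquad a_{-1}=0\;,$$
with data $a_0=\chi(h^{-1/4}y')(1+y_j)$ and $a_n=0$ for $n\geq1$ on
$\{y_d=0\}$. Then $a_n$ is supported in $|y'|\leq h^{1/4}$, and
$\partial^\alpha a_n\ll h^{-(2n+|\alpha|)/4}$. With a cutoff $\zeta_1$
between $B_{3\rho}$ and $B_{4\rho}$, put
$$w_j=W(z)\,\zeta_1e^{iy_d/h}\sum_{n\leq n_0}h^na_n\;.$$
On $B_{3\rho}$ we have
$(\Delta+\lambda^2)w_j=W(z)h^{n_0}e^{iy_d/h}\Delta a_{n_0}$. On the support
of $w_j$ we have $|x|\geq|z|-O(h^{1/4})$. Since $h^{1/4}N^2/R\leq1$, this
gives $W\geq W_0\gg W_0(z)=W(z)$ there. So (1) and (3) hold.

\medskip
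\noindent{\bf Step 2: Inner points.}
Use the coordinates $y$ of \eqref{eq:support}. The metric
$\tilde g=l^{-2}g$ has bounded derivatives and equals $I+O(|y|^2)$. Put
$\epsilon=K/\kappa$, so that $\epsilon\leq3$ and $\epsilon|p|\leq1$. We have
\begin{multline*}
l^2(\Delta+\lambda^2)e^{\kappa\psi}\\
=\kappa^2e^{\kappa\psi}\big(\tilde g(d\psi,d\psi)+1-\epsilon^2|p|^2
+\kappa^{-1}\Delta_{\tilde g}\psi\big)\;.
\end{multline*}
We make the bracket vanish with a formal series
$\psi=\sum_n\kappa^{-n}\psi_n$, where each $\psi_n$ is a formal power series
in $y$. We require $\partial_{y_d}\psi_0(0)=i$, and on $\{y_d=0\}$
$$\psi_0=\epsilon\Big(p\cdot y'-\frac L2|y'|^2\Big),\qquad\psi_1=y_j,\qquad
\psi_n=0\quad(n\geq2)\;.$$
The hyperplane is non-characteristic, so the Taylor coefficients are
determined recursively. They are polynomials in $\epsilon$, $p$, $L$ and
the derivatives of $\tilde g$ at $0$. For $\epsilon=0$ the series $\psi_0$
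is purely imaginary, so all coefficients of $\Re\psi_0$ are $O(\epsilon)$.
Differentiating the eikonal equation at $0$ gives
$$\nabla_{y'}\partial_{y_d}\psi_0(0)=-i\epsilon^2Lp,\qquad
\partial_{y_d}^2\psi_0(0)=\epsilon^3L|p|^2\leq\epsilon L\;.$$
Truncate $\psi$ at order $n_0$ in both $y$ and $\kappa^{-1}$. Then for
$|y|\leq2K^{-1/3}$,
$$\kappa\Re\psi\leq K\Big(p\cdot y'+\frac L2(y_d^2-|y'|^2)\Big)+O(1)\;.$$
By \eqref{eq:support}, $\tilde w=W(z)e^{\kappa\psi}$ satisfies (4). We put
$w_j=\chi(K^{1/3}y)\tilde w$.

After truncation, the bracket and its derivatives up to order $m$ are
$O(K^{-(n_0-m-2)/3})$ on the support of $w_j$. Where $\chi$ is not constant
we have $|\tilde w|\ll e^{-c'K^{1/3}/4}W$. Since $K\gg h^{-1/20}$, while
$\kappa$ and $1/l$ are at most $h^{-D}$, we obtain (1).

\medskip
\noindent{\bf Step 3: The jets at $z$.}
In both cases $w_j(z)=W(z)$ and
$$dw_j(z)=W(z)\big(\pi\cdot dy'+dy_j+(i\kappa+O(1))\,dy_d\big)\;,$$
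where $\pi=Kp$ at an inner point, while $\pi=0$ and $\kappa=\lambda$ at an
outer point. Write $b=(b',b_d)$ in the coordinates $y$, and put
$\Sigma_j=(b_0w_j(z)+dw_j(z)b)/W(z)$. The imaginary part of $\Sigma_0$
gives $|b_d|\ll|\Sigma_0|$. The differences $\Sigma_j-\Sigma_0$ then give
$|b'|\ll\max_j|\Sigma_j|$. Finally the real part of $\Sigma_0$ gives
$|b_0|\ll(1+|\pi|)\max_j|\Sigma_j|$. This proves (2). \qed

\end{document}
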